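\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{cleveref}

\title{Cyclotomic completion and $K(n)$-localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Einf}{\mathbb{E}_\infty}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\St}{\mathcal{A}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{question}{Question}

\begin{document}

\begin{abstract}
We ask whether higher roots of unity account for the failure of the telescope
conjecture. At every prime $p$ and every height $n\geq 3$, we show that the
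$T(n)$-local sphere is still not $K(n)$-local after all $p$-power roots of
unity of height $n$ have been adjoined. Thus cyclotomic completion differs from
$K(n)$-localization, there is a smashing localization strictly between $L_n$
and $L_n^f$, and a minimality conjecture of Hovey-Palmieri is false. Our
examples are $K$-theory spectra of fixed points of Lubin-Tate spectra.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. Let $K(n)$ be Morava $K$-theory and let $T(n)$ be the
telescope of a $v_n$-self map of a finite spectrum of type $n$. Every
$K(n)$-local spectrum is $T(n)$-local, and Ravenel's telescope conjecture
predicted the converse.

In \cite{BHLS}, Burklund-Hahn-Levy-Schlank disprove this for all $n\geq2$.
Their obstruction comes from the infinite cyclotomic extension
\[ \Omega_n=\Sph_{T(n)}[\omega^{(n)}_{p^\infty}] \]
of \cite{CSY}, a pro-Galois extension of the $T(n)$-local sphere with group
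$\Z_p^\times$.

\begin{definition}[{\cite[\S 7.3]{BCSY}}]
\emph{Cyclotomic completion} is the Bousfield localization of $T(n)$-local
spectra with respect to $\Omega_n$.
\end{definition}

This localization is smashing on $T(n)$-local spectra, and all $K(n)$-local
spectra are cyclotomically complete. The examples of \cite{BHLS} are not
cyclotomically complete. They therefore leave open a corrected form of the
telescope conjecture.

\begin{question}
Is every cyclotomically complete $T(n)$-local spectrum $K(n)$-local?
\end{question}

A positive answer would follow from an older conjecture. Let $A(n)$ be the
fiber of $T(n)\to L_nT(n)$, so that
$\langle T(n)\rangle=\langle K(n)\rangle\vee\langle A(n)\rangle$. As part of a
proposed classification of the Bousfield classes that have a finite acyclic,
Hovey-Palmieri \cite[\S 5]{HP} conjecture a positive answer to the following.

\begin{question}
For $n\geq 2$, is $\langle A(n)\rangle$ a minimal nonzero Bousfield class?
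\end{question}

We answer both questions negatively.

\begin{theorem}\label{main}
For every prime $p$ and every $n\geq3$, the spectrum $\Omega_n$ is not
$K(n)$-local.
\end{theorem}

\begin{corollary}\label{maincor}
Let $n\geq 3$.
\begin{enumerate}
\item Cyclotomic completion is not $K(n)$-localization.
\item There are strict inequalities
$0<\langle A(n)\otimes\Omega_n\rangle<\langle A(n)\rangle$.
\item There is a smashing localization of spectra strictly between $L_n$ and
$L_n^f$.
\end{enumerate}
\end{corollary}

By contrast, Burklund-Clausen-Levy have announced that the $T(n)$-local colimit
of \emph{all} finite Galois extensions of $\Sph_{T(n)}$ is a Lubin-Tate
spectrum, hence $K(n)$-local (see \cite[Th.~2]{BM}). We do not use that result.
Our argument does not decide the two questions at height $2$.

Let $E_n$ be the Lubin-Tate spectrum of the Honda formal group $\Gamma$ of
height $n$ over $\F_{p^n}$. For $\sigma\in\mathrm{Aut}(\Gamma)$, write
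$E_n^{h\sigma}$ for the homotopy fixed points of the $\Z$-action generated by
$\sigma$. We deduce \Cref{main} by taking $\sigma$ of determinant one in the
next result.

\begin{theorem}\label{Kthm}
Let $n\geq1$ and let $\sigma\in\mathrm{Aut}(\Gamma)$ be any element of infinite
order. Then $L_{T(n+1)}K(E_n^{h\sigma})$ is not $K(n+1)$-local.
\end{theorem}

For Adams operations, this is essentially the theorem of \cite{BHLS}. We also
take from there the general plan: use boundedness in $THH$ to compare a
$\Z$-action with the trivial one. The comparison in \cite{BHLS} requires a
connective model of finite type with a locally unipotent action, which is
supplied by $BP\langle n\rangle$. But an Adams operation of infinite order
never has determinant one. For general $\sigma$ we use $\tau_{\geq0}E_n$, which
is not of finite type when $n\geq 2$.

Our replacement for this comparison comes from Mathew \cite{Mat}. He uses the
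formula $THH(A)\simeq S^1\otimes A$ of \cite{MSV} to turn base-change for $THH$
into a question about monodromy along loops in spaces of $\Einf$-maps. We apply
the same idea to $THH$ twisted by an automorphism $\gamma$. A map from it to a
ring $Q$ is a map $f\colon A\to Q$ together with a path from $f$ to $f\gamma$.
When $A=\tau_{\geq0}E_n$ and $Q$ is finite, the mapping space has finitely many
components. Such a path then exists for some power $\gamma$ of $\sigma$, and no
action has to be trivialized.

The two localizations are distinguished by the order of nilpotence of an Euler
class. In Section~4 we bound this order $K(n+1)$-locally, and in Section~5 we
show that it is unbounded $T(n+1)$-locally. The estimates needed for the second
step are in Section~3. They are twisted forms of the Segal conjecture and of
canonical vanishing, whose role in this subject we learned from Hahn-Wilson
\cite{HW} and from \cite{BHLS}.

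\subsection*{Conventions}
Group actions are Borel, finite spectra are $p$-local, and $TC$ is $p$-complete.
We use the nilpotence, periodicity and thick subcategory theorems \cite{HS}
freely, together with the following results.
\begin{enumerate}
\item[(A)] For $m\geq2$, a map of ring spectra which is a
$(T(m-1)\oplus T(m))$-equivalence induces a $T(m)$-equivalence on $K$-theory
\cite{LMMT,CMNN}.
\item[(B)] For $m\geq2$ and $R$ connective, $K(R)\to TC(R)$ is a
$T(m)$-equivalence \cite{DGM,Mit90}.
\item[(C)] $L_{T(n+1)}K(E_n)\neq0$ \cite{Yuan}.
\item[(D)] Let $X$ be a cyclotomic spectrum and $M$ a spectrum with the trivial
cyclotomic structure, both bounded below. Then
$M\otimes TC(X)\to TC(M\otimes X)$ is a $p$-adic equivalence \cite[\S 2]{CMM}.
\item[(E)] $L_m$ is smashing, and $L_m\Sph$ lies in the thick $\otimes$-ideal
generated by $E_m$, hence in the one generated by $MU$ \cite[Ch.~8]{Rav}. In
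particular, a $T(m)$-local module over a $K(m)$-local ring is $K(m)$-local.
\end{enumerate}
Let $\lambda_i\colon\Z/p^i\to S^1$ be the standard faithful character. For a
character $\lambda$, the Euler class is the inclusion
$a_\lambda\colon S^0\to S^\lambda$. We say that $a_\lambda^d$ is \emph{null on
$M$} if $M\to M\otimes S^{d\lambda}$ is equivariantly nullhomotopic. This
property passes to retracts, and the exponents $d$ add in cofiber sequences.

\section{Categorical preliminaries}

Let $\mathcal{C}$ be a cocomplete $\infty$-category. Let $x\in\mathcal{C}$ have
an automorphism $\gamma$, which we regard as an action of $\Z$.

\begin{definition}
For $i\geq0$, let $\Lambda_i(x)=x_{h(p^i\Z)}$ be the homotopy orbits, formed in
$\mathcal{C}$, with the residual action of $\Z/p^i$.
\end{definition}

Thus $\Lambda_i$ is left Kan extension along $B\Z\to B\Z/p^i$. For an object
$z$ with a $\Z/p^i$-action, we have
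\begin{equation}\label{adj}
\Hom_{\mathcal{C}}(\Lambda_i(x),z)^{h\Z/p^i}\simeq
\Hom_{\mathcal{C}}(x,z)^{h\Z}.
\end{equation}
If the action on $x$ is inflated from $\Z/p^j$ with $j\leq i$, then
$\Lambda_i(x)\simeq S^1\otimes x$. Here $\Z/p^i$ acts through $\lambda_i$ on
$S^1$ and through $\Z/p^j$ on $x$.

\begin{proposition}\label{monodromy}
Let $z\in\mathcal{C}$ have an $S^1$-action, and suppose that some map
$f\colon x\to z$ is homotopic to $f\gamma$. Then for every $i$ there is a
$\Z/p^i$-equivariant map $\Lambda_i(x)\to z$, where $\Z/p^i$ acts on $z$
through $\lambda_i$.
\end{proposition}
\begin{proof}
The right side of \eqref{adj} is the space of s of a fibration over the circle
with fiber $\Hom_{\mathcal{C}}(x,z)$; that is, it is nonempty as soon as the
monodromy fixes a component of the fiber. The monodromy sends $f$ to
$\rho f\gamma^{-1}$, where $\rho\in S^1$. Since $S^1$ is connected, it fixes
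the component of $f$.
\end{proof}

Now let $A$ be an $\Einf$-ring with a $\Z$-action, so that $\Lambda_i(A)$ is
$THH$ of $A$ twisted by $\gamma^{p^i}$. Put $A_j=A^{h(p^j\Z)}$. For $i\geq j$,
the map $A_j\to A$ induces $THH(A_j)\simeq\Lambda_i(A_j)\to\Lambda_i(A)$. The
subgroup $p^j\Z/p^i\Z$ acts on the source through $S^1$. We obtain a
$\Z/p^j$-equivariant ring map
\begin{equation}\label{compare}
THH(A_j)^{hS^1}\to\Lambda_i(A)^{h(p^j\Z/p^i\Z)}.
\end{equation}

The rings $\Lambda_i(A)$ are related by Frobenius maps. These exist for any
bimodule \cite{LM,KMN}; we construct them as in \cite[\S IV.2]{NS}. Write
$C_p=p^i\Z/p^{i+1}\Z$, and let $\Z\times C_p$ act on $\Lambda_{i+1}(A)$ through
the addition map to $\Z/p^{i+1}$. The canonical map from $A$ extends to a
$\Z\times C_p$-equivariant map $A^{\otimes p}=C_p\otimes A\to\Lambda_{i+1}(A)$.
With the Tate diagonal, this gives a $\Z$-equivariant map
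\[ A\to(A^{\otimes p})^{tC_p}\to\Lambda_{i+1}(A)^{tC_p}. \]
The action on the target is inflated from $\Z/p^i$. By \eqref{adj}, we get a
natural $\Z/p^i$-equivariant map of $\Einf$-rings
\[ \varphi_i\colon\Lambda_i(A)\to\Lambda_{i+1}(A)^{tC_p}. \]
If the action on $A$ is trivial, its underlying map is the cyclotomic Frobenius
of $THH(A)$.

We also need a local description of the underlying map. Regard $A$ as a local
system on the circle $S=B(p^i\Z)$, and let $\widetilde S=B(p^{i+1}\Z)$, a
$C_p$-cover of $S$. For a space $P$ over $S$, let $A(P)$ be the colimit of $A$
over $P$, and let $\widetilde P=P\times_S\widetilde S$. Then $A(\widetilde P)$
is the colimit over $s\in P$ of the rings $\widetilde S_s\otimes A$. The Tate
diagonals $A\to(\widetilde S_s\otimes A)^{tC_p}$ assemble to a map
\[ \varphi_P\colon A(P)\to A(\widetilde P)^{tC_p}, \]
natural in $A$ and $P$. Splitting $p^i\Z\times C_p$ by means of the kernel of
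the addition map identifies $\varphi_i$ with $\varphi_S$. If the cover is
trivialized over $P$, then $A(\widetilde P)=A(P)^{\otimes p}$ and $\varphi_P$
is the Tate diagonal.

\begin{lemma}\label{tateexact}
Let $A$ be an $\Einf$-ring and $M$ a $C_p$-equivariant $A^{\otimes p}$-module.
The functor $N\mapsto(M\otimes_{A^{\otimes p}}N^{\otimes p})^{tC_p}$ on
$A$-modules is exact. The map
\[ M^{tC_p}\otimes_AN\to(M\otimes_{A^{\otimes p}}N^{\otimes p})^{tC_p} \]
induced by the Tate diagonal is an equivalence when $N$ is perfect.
\end{lemma}
\begin{proof}
A cofiber sequence $N'\to N\to N''$ gives a finite equivariant filtration of
$N^{\otimes p}$. Its extreme quotients are $N'^{\otimes p}$ and
$N''^{\otimes p}$. The others are induced from the trivial group, so they do
not contribute to the Tate construction. This proves exactness, as in
\cite[\S III.1]{NS}. The second claim reduces to the case $N=A$.
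\end{proof}

\section{Lubin-Tate spectra}

Fix $n\geq1$ and $\sigma\in\mathrm{Aut}(\Gamma)$. Put $k=\F_{p^n}$ and
$e=\tau_{\geq0}E_n$, so that
\[ \pi_*e=O[u],\qquad O=W(k)[[u_1,\dots,u_{n-1}]],\qquad |u|=2. \]
Let $\mm$ be the maximal ideal of $O$. By \cite{GH}, $\sigma$ acts on the
$\Einf$-ring $e$, compatibly with the map $e\to k$ and the trivial action on
$k$. \emph{From now on, $\gamma$ ranges over the positive powers of $\sigma$,
and $\Z$ acts on $e$ through $\gamma$.}

The ring $e$ is $T(m)$-acyclic for $m\geq n+1$. Let $U$ be a finite spectrum of
type $\geq n+1$. Then $\pi_*(e\otimes U)$ is a finitely generated
$O[u]$-module killed by powers of $p$ and $u$. In particular it is bounded.
Since $O/p$ is regular,
\begin{equation}\label{thick}
e\otimes U\text{ lies in the thick subcategory of $e$-modules generated by }
O/p=e/(p,u).
\end{equation}

The ring $\pi_0\Lambda_i(e)$ is a nonzero quotient of $O$. Let
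$Y_i=Y_i(\gamma)$ be the completion of $\Lambda_i(e)$ at its maximal ideal, and
let $Z_i=Y_{i+1}^{tC_p}$. Both are $\Einf$-rings with a $\Z/p^i$-action, and
$Y_i$ is connective. We regard $Z_i$ as an $e$-algebra through $\varphi_i$.

\begin{lemma}\label{complete}
The $e$-module $Z_i$ is $\mm$-complete. Hence the Frobenius extends uniquely to
an equivariant ring map $\varphi_i\colon Y_i\to Z_i$.
\end{lemma}
\begin{proof}
An element $f\in\mm$ acts on $Z_i$ through the $C_p$-equivariant self-map
$f^{\otimes p}$ of $Y_{i+1}$. The underlying element lies in the maximal ideal,
so $Y_{i+1}$ is complete with respect to it. The same holds for the homotopy
fixed points. It holds for the homotopy orbits as well: by connectivity, they
agree in any finite range of degrees with a finite colimit of copies of
$Y_{i+1}$, and completeness is detected on homotopy groups.
\end{proof}

\begin{lemma}\label{closedpoint}
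For all $i$ and $\gamma$:
\begin{enumerate}
\item The spectrum $\fib(\varphi_i)\otimes_ek$ has no homotopy above degree $n$.
\item The ring $Z_i\otimes_ek$ lies in the thick subcategory of its modules
generated by $THH(k)^{tC_p}$, with the module structure induced by $e\to k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write the circle $S$ as a union of two arcs $P_1,P_2$ meeting in a two-point
set $P_0$. Trivialize the cover over $P_2$, hence over $P_0$, and set
\[ B=k(P_0)\otimes_{e(P_0)}e(P_2)\simeq k\otimes_ek. \]
We base-change $\varphi_i$ along $e=e(P_1)\to k(P_1)=k$. The source becomes
$k(P_1)\otimes_{k(P_0)}B$. Since $k$ is a perfect $e$-module, \Cref{tateexact}
identifies the target with
\[ \bigl(k(\widetilde P_1)\otimes_{e(\widetilde P_1)}Y_{i+1}\bigr)^{tC_p}
\simeq\bigl(k(\widetilde P_1)\otimes_{k(P_0)^{\otimes p}}
B^{\otimes p}\bigr)^{tC_p}. \]
The completions have no effect on either tensor product. By the local
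description of the Frobenius, the resulting map is the value at $N=B$ of the
transformation
\[ \psi_N\colon k(P_1)\otimes_{k(P_0)}N\to
\bigl(k(\widetilde P_1)\otimes_{k(P_0)^{\otimes p}}N^{\otimes p}\bigr)^{tC_p} \]
given by $\varphi_{P_1}$ and the Tate diagonal of $N$. Both sides are exact,
lax symmetric monoidal functors of the $k(P_0)$-module $N$.

For $N=k(P_2)=\pi_0B$, the map $\psi_N$ is the Frobenius of $THH(k)$. On
homotopy it is the localization $k[\mu]\to k[\mu^{\pm1}]$, where $|\mu|=2$, up
to an automorphism of $k$ \cite[\S IV.4]{NS}. Its fiber therefore lies in
degrees $\leq-3$. The homotopy of $B$ is finite-dimensional over $\pi_0B=k$ and
lies in degrees $0$ to $n+3$. Both claims follow by applying $\psi$ to the
Postnikov filtration of $B$ as a module over itself.
\end{proof}

\begin{proposition}\label{segal}
Let $U$ be finite of type $\geq n+1$. There is an integer $b$, independent of
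$i$ and $\gamma$, such that $\fib(\varphi_i)\otimes U$ has no homotopy above
degree $b$.
\end{proposition}
\begin{proof}
Let $M$ be an $e$-module which is complete with respect to $f\in O$. If
$\pi_m(M/f)=0$, then $f$ is surjective on the derived $f$-complete module
$\pi_mM$, so $\pi_mM=0$. Apply this successively to $u_1,\dots,u_{n-1}$. By
Lemmas~\ref{complete} and~\ref{closedpoint}, the spectrum
$\fib(\varphi_i)\otimes_eO/p$ has no homotopy above degree $n$. Now use
\eqref{thick}.
\end{proof}

Next we show that the Euler class is uniformly nilpotent on $Z_i$, with
suitable finite coefficients. This requires a $\sigma$-invariant element, which
we obtain from a truncation of the sphere. Let $\St$ be the Steenrod algebra,
$Q_l$ the Milnor primitives, and $\St(s)$ the standard finite subalgebra
containing $Q_0,\dots,Q_s$. For a finite spectrum $V$, write
$\End(V)=V\otimes DV$.

\begin{lemma}\label{witness}
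There are a nonzero finite spectrum $V$ of type $\geq n+1$, an integer $s$, and
a class $\theta\in\pi_*(\End(V)\otimes e^{h\sigma})$ whose image $\bar\theta$
in $\End_k(H_*(V;k))$ is defined over $\F_p$ and satisfies
\[ [Q_l,\bar\theta]=0\quad(l\leq s),\qquad [Q_{s+1},\bar\theta]=\pm1. \]
\end{lemma}
\begin{proof}
Choose $U$ of type $n+1$. The rings $\End(U)\otimes e^{h\sigma}$ and
$\End(U)\otimes k$ are bounded above. For large $b$, their units thus extend
uniquely, and hence compatibly, over $W=\tau_{\leq b}\Sph_{(p)}$. The second
extension factors through $W\to\F_p$.

The spectrum $W$ is built from finitely many shifts of $\F_p$ and $\Z_{(p)}$.
As $\St$ is coherent, $H^*W$ is finitely presented. Hence
$H^*W\cong\St\otimes_{\St(s)}M$ for some $s$ and some $\St(s)$-module $M$. This
module lies in nonnegative degrees and has $M^0=\F_p$.

By \cite{Mit85}, there is a nonzero finite spectrum $V_0$ with $H^*V_0$ free
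over $\St(s+1)$. Put $G=\End(V_0)$. Then
\[ H^*(G\otimes W)\cong\St\otimes_{\St(s)}(H^*G\otimes M) \]
is free over $\St$, so that
$\pi_*(G\otimes W)=\Hom_{\St(s)}(H^*G\otimes M,\F_p)$. Using the projection
$M\to M^0$, we see that every $\St(s)$-linear endomorphism of $H^*V_0$ is in
the image of $\pi_*(G\otimes W)\to H_*G$.

The element $Q_{s+1}$ commutes with $\St(s)$ in the graded sense, and $H^*V_0$
is free over the sub-Hopf algebra $\St(s)\otimes\F_p[Q_{s+1}]/Q_{s+1}^2$. So
$Q_{s+1}$ has an $\St(s)$-linear contracting homotopy. Lift it to
$\pi_*(G\otimes W)$, and map the lift to
$\pi_*(G\otimes\End(U)\otimes e^{h\sigma})$. This gives $\theta$, with
$V=V_0\otimes U$.
\end{proof}

\begin{lemma}\label{onecomplex}
For $V$ as in \Cref{witness}, the class $a_{\lambda_i}$ is null on
$Z_i\otimes V$ for all $i$ and $\gamma$.
\end{lemma}
\begin{proof}
Let $H=THH(e^{h\sigma})$. We have $\Z/p^i$-equivariant ring maps
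$H\to Y_i\to Z_i$. Let $\lambda$ be the identity character of $S^1$, and
consider the cofiber sequence $S^{-\lambda}\to S^0\to D(S^1_+)$. View $\theta$
as an element of
\[ \pi_*(\End(V)\otimes H)=\pi_*(\End(V)\otimes H\otimes D(S^1_+))^{hS^1}. \]
Its boundary is a class
$\theta'\in\pi_{*-1}(\End(V)\otimes H\otimes S^{-\lambda})^{hS^1}$ with
$a_\lambda\theta'=0$. It induces an equivariant $Z_i$-module map from a shift
of $Z_i\otimes V$ to $Z_i\otimes V\otimes S^{-\lambda_i}$, whose composite with
$a_{\lambda_i}$ is null. It suffices to show that the cofiber $C$ of this map
vanishes. For this we may forget the action.

The image of the underlying class of $\theta'$ in
$\pi_*(\End(V)\otimes THH(k))$ is $\pm\delta(\bar\theta)$, where
$\delta\colon\Sigma\F_p\to THH(\F_p)$ comes from the circle action. The
$\F_p$-linear extension of $\delta$ induces the suspension map from the dual
Steenrod algebra to $THH_*(\F_p)$. This map kills decomposables. By
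B\"okstedt's calculation \cite{Bok}, it sends the generator of degree $2p^l-1$
to a nonzero multiple of $\mu^{p^l}$. Therefore
$\delta=\sum_lc_l\mu^{p^l}Q_l$ with $c_l\neq0$, and
\[ \delta(\bar\theta)=\pm c_{s+1}\mu^{p^{s+1}}+
\sum_{l>s+1}\pm c_l\mu^{p^l}[Q_l,\bar\theta]. \]
The operators in the last sum strictly lower the degree in $H_*V$. So
$\delta(\bar\theta)$ is invertible once $\mu$ is inverted, and
$C\otimes_{Z_i}THH(k)^{tC_p}=0$.

By \Cref{closedpoint}, it follows that $C\otimes_ek=0$. Since $C$ is
$\mm$-complete, $C/u=0$. But $u$ acts nilpotently on $C$ by \eqref{thick}, so
$C=0$.
\end{proof}

The complex $V$ may have large type. Purity allows us to lower it.

\begin{proposition}\label{eulernil}
Let $V'$ be finite of type $\geq n+2$. There is an integer $c$, independent of
$i$ and $\gamma$, such that $a_{\lambda_i}^c$ is null on $Z_i\otimes V'$.
\end{proposition}
\begin{proof}
Form the colimit along the Euler classes
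\[ \Theta=\varinjlim_c\ \prod_{i,\gamma}
(Z_i\otimes S^{c\lambda_i})^{h\Z/p^i}. \]
By \Cref{onecomplex}, $\Theta\otimes V=0$. Through the trace and
\eqref{compare}, each term of the colimit is a module over $K(e^{h\sigma})$. By
(A), $\Theta$ is therefore $T(m)$-acyclic for $m\geq n+2$.

Suppose that $m\geq n+2$ and that $\Theta$ annihilates the finite spectra of
type $>m$. A $v_m$-self map of a type $m$ complex then becomes an equivalence
after tensoring with $\Theta$. Since $\Theta$ annihilates the telescope, it
annihilates the complex. By descending induction, $\Theta\otimes\End(V')=0$.

The family of units in the term $c=0$ of $\Theta\otimes\End(V')$ thus dies at a
finite stage $c$. Its components at that stage represent the module maps
$a_{\lambda_i}^c$ on $Z_i\otimes V'$.
\end{proof}

\section{Descent along $MU$}

For the rest of the proof of \Cref{Kthm}, assume that $\sigma$ has infinite
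order and is strict, i.e., acts trivially on the tangent space of $\Gamma$. The
closure of the group generated by $\gamma$ is then isomorphic to $\Z_p$. Put
\[ R_j=R_j(\gamma)=e^{h(p^j\Z)}, \]
a $(-1)$-connective $\Einf$-ring with a $\Z/p^j$-action. The skeletal
filtration of the cyclic bar construction shows that $THH(R_j)$ is also
$(-1)$-connective.

Descent along $\Sph\to MU$ for $K$-theory and $TC$ is due to Dundas-Rognes
\cite{DR}. We need a version with a finite exponent. We first treat the cover.

\begin{lemma}\label{etale}
Let $D=L_{K(n)}(E_n\otimes MU)$ and $D_j=D^{h(p^j\Z)}$. Then
$\pi_0D_0\to\pi_0D_j$ is a $\Z/p^j$-Galois extension of commutative rings, and
$\pi_*D_j\cong\pi_0D_j\otimes_{\pi_0D_0}\pi_*D_0$.
\end{lemma}
\begin{proof}
The action on $D$ is $MU$-linear. The sequence $I_n=(p,v_1,\dots,v_{n-1})$ in
$MU_*$ is regular on $\pi_*D$. The quotient
$\bar D=k[u^{\pm1},b_1,b_2,\dots]$ is the ring of functions on the scheme of
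coordinates on $\Gamma$, and $\Z_p$ acts on this ring with open stabilizers.

The geometric points of its degree zero part are coordinates up to scaling. A
strict automorphism which rescales a coordinate is the identity, so $\Z_p$ acts
freely on these points. The geometric points of the $p^j\Z_p$-invariant subring
are the $p^j\Z_p$-orbits, and $\Z/p^j$ acts freely on those. Thus the invariant
subrings form a tower of Galois extensions. By Galois descent, the continuous
cohomology $H^1(p^j\Z_p,\bar D)$ vanishes. That is, $\gamma^{p^j}-1$ is
surjective on $\bar D$.

It follows that $\pi_*(D_j/I_n)=\bar D^{p^j\Z_p}$, which is even. Since $D_j$
is $I_n$-complete, $\pi_*D_j$ is even and complete, with this quotient. By
evenness, $\pi_*D_j=(\pi_*D)^{p^j\Z}$, so $\pi_*D_0=(\pi_*D_j)^{\Z/p^j}$. By
completeness, freeness of the action on $\mathrm{Spec}\,\pi_0D_j$ can be checked
modulo $I_n$, where we have seen it. This proves the first claim, and the second
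follows by Galois descent.
\end{proof}

\begin{lemma}\label{oncover}
The class $a_{\lambda_j}$ is null on every $\Z/p^j$-equivariant module over
$L_{T(n+1)}K(R_j\otimes MU)$.
\end{lemma}
\begin{proof}
Put $D'_j=\tau_{\geq0}D_j$ and $D'_\infty=\varinjlim D'_j$. The maps
$R_j\otimes MU\to D_j\leftarrow D'_j$ are $T(n)$-equivalences of
$T(n+1)$-acyclic rings. By (A) and (B), the ring in the statement is
equivariantly equivalent to $L_{T(n+1)}TC(D'_j)$.

By \Cref{etale}, $D'_j\to D'_\infty$ is an ind-\'etale $\Z_p$-Galois extension.
The map $D'_j\to(D'_\infty)^{h(p^j\Z)}$ is a $p$-adic equivalence. Indeed,
after faithfully flat base-change to $D'_\infty$, this reduces to the formula
$C^0(\Z_p,\F_p)^{h\Z}\simeq\F_p$ for the translation action on continuous
functions. \'Etale base-change \cite[Th.~1.3]{Mat} gives
$THH(D'_\infty)\simeq THH(D'_j)\otimes_{D'_j}D'_\infty$. Since $\Z$-fixed
points are a finite limit, we get an equivariant equivalence of rings
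\[ TC(D'_j)\simeq TC(D'_\infty)^{h(p^j\Z)}. \]
The Euler class in this ring is the image of
$a_{\lambda_j}\in\pi_0(S^{\lambda_j})^{h\Z}$. That element is zero, because a
complex line bundle on the circle has a nowhere vanishing section.
\end{proof}

\begin{proposition}\label{upper}
There is an integer $d\geq 1$, independent of $j$ and $\gamma$, such that
$a_{\lambda_j}^d$ is null on $L_{K(n+1)}TC(R_j)$.
\end{proposition}
\begin{proof}
Let $X\to X'\to X''$ be maps of cyclotomic spectra, each of which is null as an
$S^1$-equivariant map. We claim that the composite is null as a cyclotomic map.
By the equalizer formula for mapping spectra \cite[\S II.1]{NS}, the first map
is the boundary of an equivariant map $X\to\Sigma^{-1}X'^{tC_p}$. The composite
is the boundary of $X\to\Sigma^{-1}X'^{tC_p}\to\Sigma^{-1}X''^{tC_p}$, which is
null. (We use only the Frobenius at $p$.)

Let $J$ be the fiber of $\Sph\to THH(MU)$ in cyclotomic spectra, and give $MU$
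the trivial cyclotomic structure. The map $MU\to MU\otimes THH(MU)$ has an
$S^1$-equivariant retraction, induced by $THH(MU)\to MU$. Hence both maps in
\[ MU\otimes J\otimes J\to MU\otimes J\to MU \]
are $S^1$-equivariantly null, and the composite is cyclotomically null. So $MU$
is a retract of an extension of $MU\otimes THH(MU)$ by
$MU\otimes J\otimes THH(MU)$.

Tensor with $THH(R_j)$ and apply $L_{T(n+1)}TC$. By (D) and the trace,
$L_{T(n+1)}(MU\otimes TC(R_j))$ is equivariantly a retract of an extension of
two modules over $L_{T(n+1)}K(R_j\otimes MU)$. By \Cref{oncover},
$a_{\lambda_j}^2$ is null on it.

Consider the spectra $M$ such that some power of $a_{\lambda_j}$, independent
of $j$ and $\gamma$, is null on $L_{T(n+1)}(M\otimes TC(R_j))$. They form a
thick $\otimes$-ideal containing $MU$. By (E), it contains $L_{n+1}\Sph$, which
is the assertion.
\end{proof}

\section{The counterexample}

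We now show that \Cref{upper} has no telescopic analog.

\begin{proposition}\label{lower}
For every $d\geq1$, there are $j$ and $\gamma$ such that $a_{\lambda_j}^d$ is
not null on $L_{T(n+1)}TC(R_j)$.
\end{proposition}

Fix $d$, put $q=p^{n+1}$, and choose $j$ with $q^j\geq2d+2$. Let $F$ be the
cofiber of $a_{\lambda_j}^{d+1}\colon S^{-\lambda_j}\to S^{d\lambda_j}$. It is
built from finitely many free $\Z/p^j$-cells. Let $y\colon S^0\to F$ be the
map induced by $a_{\lambda_j}^d$.

Choose a finite ring spectrum $U$ of type $n+1$. Choose a $v_{n+1}$-self map
$v$ of $U$ which acts on $K(n+1)_*U$ by a power of $v_{n+1}$. For a ring $A$
with an action of $\Z/p^i$, where $i\geq j$, let
\[ y_N(A)\in\pi_{N|v|}(A\otimes U\otimes F)^{h\Z/p^i} \]
be the product of the unit of $A$, the class $v^N(1)$, and $y$. These classes
are preserved by equivariant ring maps.

We begin with the untwisted case. Let $X$ be the $p$-completion of $THH(e)$, on
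which $\Z/p^i$ acts through $\lambda_i$.

\begin{lemma}\label{untwisted}
For every $N$, there is an $i\geq j$ such that $y_N(X)\neq0$.
\end{lemma}
\begin{proof}
Let $\kappa$ be connective Morava $K$-theory of height $n+1$, as an
$\mathbb{E}_1$-$MU$-algebra \cite{Ang}. Put $P=(\kappa\otimes X)^{hS^1}$. The
ring $\pi_*P$ has central elements $w=v_{n+1}$ and $t$, the complex
orientation.

We claim that $wt$ is not nilpotent. Otherwise
$P[t^{-1}]=(\kappa\otimes X)^{tS^1}$ is $T(n+1)$-acyclic. So is
$(\kappa\otimes X)_{hS^1}$, since $X$ is an $e$-module. Then $P$ and
$TC(\kappa\otimes X)$ are $T(n+1)$-acyclic too. By (D), this gives
$K(n+1)\otimes TC(e)=0$. As $TC(e)$ is a ring, it is then $T(n+1)$-acyclic,
contrary to (A), (B) and (C).

The class $v^N(1)$ is nonzero in $K(n+1)_*U$. Since $U$ is finite, some map from
$U$ to a shift of $\kappa$ carries it to a power $w^r$. The $p$-series of
$\kappa$ is a unit multiple of $wt^q$. Choose $i>j$ so large that
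$x=[p^{i-j}](t)$ is divisible by $w^rt$.

By the Thom isomorphism, $(\kappa\otimes X\otimes F)^{h\Z/p^i}$ is a shift of
the iterated cofiber $P/(x^{d+1},[p^j](x))$, and $y_N(X)$ maps to $w^rx^d$. The
element $[p^j](x)$ is divisible by $x^{2d+2}$, so it acts by zero on
$\pi_*(P/x^{d+1})$. If $y_N(X)=0$, we therefore have
$w^rx^d\in x^{d+1}\pi_*P$. Hence $w^rx^d(1-tz)=0$ for some $z$. The element
$1-tz$ is a unit, because its image in $\pi_0(\kappa\otimes X)$ is $1$. Thus
$w^rx^d=0$. This is impossible, since $x$ is a unit multiple of a monomial in
$w$ and $t$.
\end{proof}

We transport this class to the twisted case through a finite quotient.

\begin{lemma}\label{finite}
The ring $X$ is the limit of a tower of connective $S^1$-equivariant
$\Einf$-rings $X_m$, each with finite total homotopy and with $\pi_0X_m$ a
nonzero quotient of $O$. Each set $\pi_0\Hom_{\Einf}(e,X_m)$ is finite.
\end{lemma}
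\begin{proof}
The spectrum $X\otimes_eO/p\simeq THH(O/p;O/p\otimes_eO/p)$ is built from
finitely many shifts of $THH(O/p)$. Its homotopy groups are finitely generated
over $O$ by \cite{DM}, as $O/p$ is noetherian and $F$-finite. Since $X$ is
connective and $p$-complete, the same holds for $X$. So $X$ is a noetherian
$\Einf$-ring with $\pi_0X=O$.

Let $I$ be the fiber of the equivariant map $X\to k$, a connective almost
perfect $X$-module. The $m$th partial totalization of the cobar construction of
$X\to k$ is an equivariant $\Einf$-ring, namely the cofiber of
$I^{\otimes(m+1)}\to X$ (tensor powers over $X$). It is built from the modules
$I^{\otimes l}\otimes_Xk$ for $l\leq m$, so its homotopy groups are finite. Let
$X_m$ be its $m$-truncation.

We must show that $\varprojlim I^{\otimes m}=0$. The tower
$I^{\otimes m}\otimes_XM$ is pro-zero for $M=k$, hence for every $M$ with
finite total homotopy. This includes every truncation of the Koszul complex
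$X/(p,u_1,\dots,u_{n-1})$. By connectivity, $\varprojlim I^{\otimes m}$
vanishes after tensoring with the Koszul complex. It is also $\mm$-complete, so
it is zero.

Finally, $k$ is almost of finite presentation over both $\Sph$ and $e$. The
cotangent complexes $L_{k/\Sph}$ and $L_{k/e}$ are thus almost perfect
\cite[\S 7.4.3]{HA}, and $L_{e/\Sph}\otimes_ek$ has finite homotopy groups. The
map $X_m\to k$ is a finite composite of square-zero extensions by shifts of
finite modules. At each step, a map from $e$ has finitely many lifts up to
homotopy. There are finitely many maps $e\to k$, which proves the last claim.
\end{proof}

\begin{lemma}\label{twisted}
For every $N$, there are $i\geq j$ and $\gamma$ such that
$y_N(Y_i(\gamma))\neq0$.
\end{lemma}
\begin{proof}
Choose $i$ as in \Cref{untwisted}. The homotopy groups of
$(X_m\otimes U\otimes F)^{h\Z/p^i}$ are finite, so this tower has no
$\varprojlim^1$. Hence $y_N(X_m)\neq0$ for some $m$.

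Precomposition with $\sigma$ permutes the finite nonempty set
$\pi_0\Hom_{\Einf}(e,X_m)$. Let $\gamma$ be a positive power of $\sigma$ which
acts trivially on it. \Cref{monodromy} gives an equivariant ring map
$\Lambda_i(e)\to X_m$. It factors through $Y_i$, since $\mm$ acts nilpotently
on $X_m$. This map carries $y_N(Y_i)$ to $y_N(X_m)$.
\end{proof}

Here $\gamma$ depends on $N$. The estimates of Section~3 remove that
dependence.

\begin{lemma}\label{step}
There is an $N_0$ such that, for all $N\geq N_0$, all $i\geq j$ and all
$\gamma$,
\[ y_N(Y_i)\neq0\quad\Longrightarrow\quad y_{N+1}(Y_{i+1})\neq0. \]
\end{lemma}
\begin{proof}
For a finite spectrum $M$, we have natural maps
\[ (Y_i\otimes M\otimes F)^{h\Z/p^i}\xrightarrow{\ \varphi_i\ }
(Z_i\otimes M\otimes F)^{h\Z/p^i}\xleftarrow{\ \mathrm{can}\ }
(Y_{i+1}\otimes M\otimes F)^{h\Z/p^{i+1}}. \]
The second is induced by $Y_{i+1}^{hC_p}\to Y_{i+1}^{tC_p}$; note that $C_p$
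acts trivially on $F$. Both come from ring maps, so
$\varphi_i(y_N(Y_i))=\mathrm{can}(y_N(Y_{i+1}))$.

Homotopy fixed points preserve upper bounds on homotopy. By \Cref{segal}, the
map $\varphi_i$ for $M=U$ is therefore injective on homotopy in large degrees.
Here and below, ``large'' is independent of $i$ and $\gamma$.

We claim that for $M=U/v$, the map $\mathrm{can}$ is zero in large degrees.
Take $c$ as in \Cref{eulernil} for $V'=U/v$, and let $z$ be a class in the
source of $\mathrm{can}$. Then $\varphi_{i+1}(a_{\lambda_{i+1}}^cz)=0$. By
\Cref{segal}, $\varphi_{i+1}$ is injective in large degrees with coefficients
in $U/v\otimes F\otimes S^{c\lambda_{i+1}}$. So $a_{\lambda_{i+1}}^cz=0$ if $z$
has large degree. Since $C_p$ acts freely on the unit circle of
$\lambda_{i+1}$, the Euler class becomes an equivalence under $(-)^{tC_p}$.
Hence $\mathrm{can}(z)=0$.

Now suppose that $N$ is large and $y_{N+1}(Y_{i+1})=0$. Then $y_N(Y_{i+1})$ is
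killed by $v$, so it is the boundary of a class $z$ with coefficients in $U/v$.
The claim gives $\mathrm{can}(y_N(Y_{i+1}))=0$. Injectivity of $\varphi_i$ then
gives $y_N(Y_i)=0$.
\end{proof}

\begin{proof}[Proof of \Cref{lower}]
Apply \Cref{twisted} with $N=N_0$ to obtain $i$ and $\gamma$. By \Cref{step},
$y_{N_0+l}(Y_{i+l})\neq0$ for every $l\geq0$. The map \eqref{compare} carries
$y_{N_0+l}(TC(R_j))$ to this class. So the element
\[ y_0(TC(R_j))\in\pi_0(TC(R_j)\otimes U\otimes F)^{h\Z/p^j} \]
is not killed by any power of $v$.

Since $F$ is finite and free, the functor $(-\otimes F)^{h\Z/p^j}$ commutes
with filtered colimits. Moreover,
$TC(R_j)\otimes U[v^{-1}]\simeq L_{T(n+1)}TC(R_j)\otimes U$. Hence
$y_0(L_{T(n+1)}TC(R_j))\neq0$. As $y$ factors through $a_{\lambda_j}^d$, this
power of the Euler class is not null on $L_{T(n+1)}TC(R_j)$.
\end{proof}

The results of the introduction follow.

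\begin{proof}[Proof of \Cref{Kthm}]
Suppose that $L_{T(n+1)}K(E_n^{h\sigma})$ is $K(n+1)$-local. By (E), this
remains true when $\sigma$ is replaced by a power, so we may assume that
$\sigma$ is strict. By (A), this ring is $L_{T(n+1)}K(e^{h\sigma})$. Each
$L_{T(n+1)}TC(R_j)$ is an algebra over it, and so equals $L_{K(n+1)}TC(R_j)$.
Now \Cref{upper} contradicts \Cref{lower}.
\end{proof}

\begin{proof}[Proof of \Cref{main}]
Let $n\geq2$. We show that $\Omega_{n+1}$ is not $K(n+1)$-local.

The ring $L_{K(n)}\Omega_n$ is the continuous homotopy fixed point spectrum of
$E_n$ for the kernel of the determinant \cite{CSY}. The kernel of
$\det\colon\mathrm{Aut}(\Gamma)\to\Z_p^\times$ is a $p$-adic Lie group of
dimension $n^2-1>0$, so it contains an element $\sigma$ of infinite order. We
obtain a map of $\Einf$-rings $\Omega_n\to E_n^{h\sigma}$. By \Cref{Kthm} and
(E), the ring $L_{T(n+1)}K(\Omega_n)$ is not $K(n+1)$-local.

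On the other hand, the cyclotomic redshift theorem of
Ben-Moshe-Carmeli-Schlank-Yanovski \cite{BMCSY} gives an equivalence
\[ L_{T(n+1)}K(\Omega_n)\simeq
L_{T(n+1)}\bigl(K(\Sph_{T(n)})\otimes\Omega_{n+1}\bigr). \]
The right side is an $\Omega_{n+1}$-module. By (E) again, $\Omega_{n+1}$ is not
$K(n+1)$-local.
\end{proof}

\begin{proof}[Proof of \Cref{maincor}]
The ring $\Omega_n$ is local with respect to itself, so (1) follows from
\Cref{main}.

For (2), the map $\Omega_n\to L_n\Omega_n$ is not a $T(n)$-equivalence by
\Cref{main}. Thus $A(n)\otimes\Omega_n\neq0$. Let $G$ be the fiber of the
cyclotomic completion of $\Sph_{T(n)}$. It is nonzero by \cite{BHLS}, and
$T(n)\otimes\Omega_n\otimes G=0$. In particular,
$A(n)\otimes\Omega_n\otimes G=0$. Since $K(n)\otimes\Omega_n\neq0$, the
K\"unneth formula gives $K(n)\otimes G=0$. Hence
$A(n)\otimes G\simeq T(n)\otimes G\neq0$, and the second inequality is strict.

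For (3), let $M$ be the fiber of $L_n^f\Sph\to L_{n-1}^f\Sph$. Cyclotomic
completion is smashing on $T(n)$-local spectra, so the cofiber of
\[ M\otimes G\to M\otimes\Sph_{T(n)}\simeq M\to L_n^f\Sph \]
is an idempotent algebra. It defines a smashing localization between $L_n^f$
and $L_n$, because $M\otimes G$ is $L_n$-acyclic. A $T(n)$-local spectrum is
local for it exactly when it is cyclotomically complete. Thus it differs from
$L_n^f$ because $G\neq0$, and from $L_n$ by (1).
\end{proof}

\end{document}
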